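\documentclass{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assume}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\Vh}{\mathbb{V}_h}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\RE}{Re}

\begin{document}

\title[Lavrentiev gaps for autonomous convex problems]{The Lavrentiev phenomenon and the failure of conforming finite elements for autonomous convex problems}
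\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when conforming Galerkin methods converge for convex variational problems whose integrand depends only on the gradient and has $(p,q)$--growth. In dimension $d$, convergence is known if $1/p-1/q\le 1/(d-1)$. For every other pair of exponents we construct a vectorial problem, with smooth data on a Lipschitz polytope, that has a Lavrentiev gap and whose solution is not the limit of any conforming method. To our knowledge, these are the first Lavrentiev gaps for convex integrands of the form $F(Du)$. In three dimensions the domain can be smooth and diffeomorphic to a ball. For $d\ge4$ the integrand can be an explicit one with orthotropic growth.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Intro}

This work addresses the question of whether conforming finite elements converge for convex variational problems with anisotropic growth. Let $\Omega\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain. We wish to approximate the map $u:\Omega\to\R^m$ that minimizes
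\begin{equation}
\label{eq:Problem}
  J(v)=\int_\Omega \big(F(Dv)-f\cdot v\big)\diff x, \qquad v=g \ \text{ on }\partial\Omega.
\end{equation}
The integrand $F$ is strictly convex, depends on the gradient alone, and grows between the powers $p$ and $q$, where $1<p<q<\infty$; see Section~\ref{sub:Growth}. The model is the orthotropic integrand
\begin{equation}
\label{eq:Ortho}
  F(\xi)=\sum_{i=1}^{md}\frac1{p_i}|\ell_i\cdot\xi|^{p_i},\qquad p\le p_i\le q,
\end{equation}
where $\{\ell_i\}$ is an orthonormal basis of $\R^{m\times d}$. For $m=1$ and the canonical basis, Balci, Diening and Salgado \cite{BDS} proved a best approximation property and, under a regularity assumption, optimal rates on Cartesian meshes of the cube. Their experiments show the same rates on unstructured meshes and on curved and multiply connected domains. This suggests that convergence, at least, should need no restriction on the geometry or on the exponents.

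A conforming method only sees Lipschitz maps. It can therefore find the minimum only if there is no \emph{Lavrentiev gap}, that is, if the infimum of $J$ over regular maps equals its minimum. Gaps were discovered in \cite{Lav}. They are known for integrands that depend on $x$ \cite{Zhikov,ELM,BDSur}, for integrands that depend on $u$ \cite{AM}, and for polyconvex integrands \cite{Ball,FHM}. Their numerical treatment is studied in \cite{BK,Ortner,BOS}. For convex integrands of the gradient alone, the results we know of all exclude a gap. Mollification and Jensen's inequality do so in the interior and, after a dilation, on strictly star-shaped domains. For $m=1$ there is no gap, whatever the exponents \cite{BMT,Bousquet}. For systems on Lipschitz domains, Koch, Ruf and Sch\"affner \cite{KRS} proved that there is none if
\begin{equation}
\label{eq:Threshold}
  \frac1p-\frac1q\le\frac1{d-1}.
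\end{equation}
We are not aware of any earlier example of a gap for \eqref{eq:Problem}, for any exponents.

Our main result, Theorem~\ref{thm:Main}, is that \eqref{eq:Threshold} is also necessary. Whenever it fails, there is a problem \eqref{eq:Problem} with smooth data that has a gap, and the solutions of all conforming methods stay a fixed $L^1$ distance away from $u$. No choice of mesh or polynomial degree avoids this. For $d\ge4$ it happens already for \eqref{eq:Ortho}, with two of the exponents equal to $q$. In that case the method converges to a second, spurious, weak solution of the Euler--Lagrange system.

The obstruction cannot be a local one, since near each boundary point a small translation pushes a map into the domain without raising its energy. We use domains that wind around the subspace $\{y=0\}$, where $y=(x_{d-1},x_d)$, like a spiral staircase. Integrating out the other variables turns such a domain into a planar sector of angle larger than $2\pi$, on which no common translation exists. There we build maps that lift to a field $\sigma$ and a finite energy map $u_*$, with zero trace, such that
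\begin{equation}
\label{eq:Key}
  \int_\Omega\sigma\cdot\calA Dv\diff x=0\quad\forall v\in C_c^\infty(\Omega),
  \qquad
  \int_\Omega\sigma\cdot\calA Du_*\diff x<0,
\end{equation}
for a constant linear map $\calA$. Detecting a gap through such a failure of integration by parts is an idea of Zhikov \cite{Zhikov}, developed in \cite{BDSur}. Prescribing homogeneous maps first and fitting the integrand to them afterwards is in the spirit of \cite{SY}.

The paper is arranged as follows. Section~\ref{sec:Prelim} fixes the notation and the continuous problem. In Section~\ref{sec:FEM} we describe the discretization, state the main result, and reduce it to \eqref{eq:Key}. Section~\ref{sec:Construction} contains the constructions. Examples and the limits of our results are discussed in Section~\ref{sec:Examples}.

\section{Notation and preliminaries}
\label{sec:Prelim}

We write $A\lesssim B$ if $A\le cB$ with an inessential constant $c$, and $A\eqsim B$ if also $B\lesssim A$. A dot denotes the real Euclidean inner product, also for matrices and for $\C=\R^2$. We omit the target in the notation for function spaces. The norm of $L^s(\Omega)$ is $\|\cdot\|_s$, and $s'=s/(s-1)$.

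\subsection{Growth conditions}
\label{sub:Growth}

The exponents $1<p<q<\infty$ are fixed throughout.

\begin{assume}[growth]
\label{assume:growth}
The function $F:\R^{m\times d}\to[0,\infty)$ is strictly convex, and
\[
  |\xi|^p\lesssim 1+F(\xi)\lesssim 1+|\xi|^q,\qquad\forall\xi\in\R^{m\times d}.
\]
\end{assume}

\begin{example}[an orthotropic system]
\label{ex:Ortho}
Let $d\ge4$ and $m=2(d-1)$. Write $x=(x',y)\in\R^{d-2}\times\C$ and $v=(\Phi,W)\in\C\times\C^{d-2}$. Define the linear map $\calA:\R^{m\times d}\to\C$ by
\begin{equation}
\label{eq:Dbar}
  \calA Dv=\partial_{\bar y}\Phi+\sum_{j=1}^{d-2}\partial_{x_j}W_j,\qquad \partial_{\bar y}=\tfrac12(\partial_{y_1}+i\partial_{y_2}).
\end{equation}
The real and imaginary parts of \eqref{eq:Dbar} involve disjoint sets of entries of $Dv$. After normalization they are therefore the first two members $\ell_1,\ell_2$ of an orthonormal basis. Take \eqref{eq:Ortho} with $p_1=p_2=q$ and $p_i=p$ for $i>2$. Then Assumption~\ref{assume:growth} holds, and $1+F(\xi)\eqsim1+|\xi|^p+|\calA\xi|^q$.
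\end{example}

\subsection{The continuous problem}
\label{sub:Problem}

Let $f\in L^{p'}(\Omega)$, let $g$ be locally Lipschitz on $\R^d$, and set $E(v)=\int_\Omega F(Dv)\diff x$. A sequence in $g+W^{1,p}_0(\Omega)$ on which $E$ is bounded has a subsequence that converges in $L^p$ and weakly in $W^{1,p}$, and $E$ is lower semicontinuous for this convergence. By strict convexity, $J$ has a unique minimizer $u$ in $g+W^{1,p}_0(\Omega)$. Every minimizing sequence has bounded energy $E$ and converges to $u$ in $L^p$.

\begin{defn}[inaccessible minimizer]
The minimizer $u$ is \emph{inaccessible} if $E(v_n)\to\infty$ for every sequence $v_n\in g+W^{1,q}_0(\Omega)$ that converges to $u$ in $L^1$.
\end{defn}

\section{Discretization}
\label{sec:FEM}

A conforming method is given by a finite dimensional space $\Vh\subset W^{1,q}_0(\Omega)$. This covers continuous finite elements of any degree on any mesh. The discrete solution $u_h$ is the minimizer of $J$ in $g+\Vh$. A family $\{\Vh\}_{h>0}$ is \emph{consistent} if every $w\in C_c^\infty(\Omega)$ is the $W^{1,q}$--limit, as $h\to0$, of functions $w_h\in\Vh$.

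\begin{lemma}[gap]
\label{lem:Gap}
If $u$ is inaccessible, there is $c>0$ such that
\[
  \inf_{g+W^{1,q}_0(\Omega)}J\ge J(u)+c,
  \qquad\text{and}\qquad
  \|u-u_h\|_1\ge c\quad\text{for every }\Vh.
\]
\end{lemma}
\begin{proof}
A minimizing sequence for $J$ that lies in $g+W^{1,q}_0(\Omega)$ would converge to $u$ with bounded energy. This gives the first claim. The second follows because $J(u_h)\le J(g)$ bounds $E(u_h)$ independently of $\Vh$.
\end{proof}

We can now state the main result. Part (a) is due to \cite{KRS}; parts (b)--(d) are new.

\begin{thm}[sharp threshold]
\label{thm:Main}
Let $d\ge2$ and $1<p<q<\infty$.
\begin{enumerate}
\item[(a)] If \eqref{eq:Threshold} holds, then for all $m$, $\Omega$, $f$, $g$, and all $F$ as in Assumption~\ref{assume:growth}, the infimum of $J$ over $g+C_c^\infty(\Omega)$ equals $J(u)$. For every consistent family, $u_h\to u$ in $L^p$.
\item[(b)] If \eqref{eq:Threshold} fails, there are $m$, an integrand $F$ as in Assumption~\ref{assume:growth}, and a Lipschitz polytope $\Omega$ with the following property. The minimizer is inaccessible for $f=0$ and a suitable polynomial $g$, and also for $g=0$ and a suitable $f\in C_c^\infty(\Omega)$.
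\item[(c)] In (b), the polytope can be replaced by a $C^1$ domain diffeomorphic to a ball. This domain can be of class $C^\infty$ if $1/p-1/q>2/(d+1)$, which is no restriction when $d=3$.
\item[(d)] If $d\ge4$, then (b) holds with the orthotropic integrand of Example~\ref{ex:Ortho}.
\end{enumerate}
\end{thm}

We include the short proof of (a), so that both sides of the threshold can be checked here. As in \cite{KRS}, it uses cutoff functions adapted to $u$; see also \cite{BS}.

\begin{proof}[Proof of Theorem~\ref{thm:Main}(a)]
Extend $w=u-g$ by zero. Since $\Omega$ is Lipschitz, we can cover $\bar\Omega$ by finitely many balls $B(x_j,r_j)$ and find vectors $n_j$ such that $x+B(\eps n_j,2\eps)\subset\Omega$ for all $x\in\bar\Omega\cap\bar B(x_j,2r_j)$ and all small $\eps$.

By \eqref{eq:Threshold} and the Sobolev embedding on spheres, $w\in L^q(\partial B(x_j,r))$ for almost every $r$. These norms are thus bounded for $r$ in a set $R_j\subset(r_j,2r_j)$ of positive measure. Put
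\[
  \psi_j(x)=\frac{|R_j\cap(|x-x_j|,\infty)|}{|R_j|},\qquad \chi_j=\psi_j\prod_{i<j}(1-\psi_i).
\]
The $\chi_j$ form a Lipschitz partition of unity near $\bar\Omega$, and $w\otimes\nabla\chi_j\in L^q$.

Let $T_j$ be the convolution with a mollifier supported in $B(\eps n_j,\eps)$. Then $w_\eps=\sum_jT_j(\chi_jw)$ belongs to $C_c^\infty(\Omega)$ and tends to $w$ in $W^{1,p}$. Moreover, $\mu_\eps=\sum_jT_j\chi_j\to1$ uniformly on $\Omega$. For fixed $\lambda\in(0,1)$ and small $\eps$, write
\begin{align*}
  D(g+\lambda w_\eps)&=\lambda\sum_jT_j(\chi_jDu)+(1-\lambda\mu_\eps)Q_\eps,\\
  (1-\lambda\mu_\eps)Q_\eps&=Dg-\lambda\sum_jT_j(\chi_jDg)+\lambda\sum_jT_j(w\otimes\nabla\chi_j).
\end{align*}
Since $\sum_jw\otimes\nabla\chi_j=0$, we have $Q_\eps\to Dg$ in $L^q(\Omega)$. Jensen's inequality gives
\[
  F(D(g+\lambda w_\eps))\le\lambda\sum_jT_j\big(\chi_jF(Du)\big)+(1-\lambda\mu_\eps)F(Q_\eps).
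\]
Hence $\limsup_{\eps\to0}E(g+\lambda w_\eps)\le\lambda E(u)+(1-\lambda)E(g)$, and $\lambda\to1$ proves the first claim. Since $J$ is continuous on $W^{1,q}$, the solutions of a consistent family form a minimizing sequence.
\end{proof}

The remaining parts rest on the existence of the objects in \eqref{eq:Key}.

\begin{assume}[obstruction]
\label{assume:obstruction}
There are a Euclidean space $Z$, a linear map $\calA:\R^{m\times d}\to Z$, and a closed convex cone $\calK\subset Z$ such that:
\begin{enumerate}
\item[(O1)] $F\ge0$ is strictly convex, and $1+F(\xi)\eqsim1+|\xi|^p+\dist(\calA\xi,\calK)^q$.
\item[(O2)] There is $\sigma\in L^{q'}(\Omega;Z)$ with $\sigma(x)\cdot\zeta\le0$ for all $x\in\Omega$ and $\zeta\in\calK$, and with $\int_\Omega\sigma\cdot\calA Dv\diff x=0$ for all $v\in C_c^\infty(\Omega)$.
\item[(O3)] There is $u_*\in W^{1,p}_0(\Omega)$ with $E(u_*)<\infty$ and $\int_\Omega\sigma\cdot\calA Du_*\diff x<0$.
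\item[(O4)] Every $Z$--valued polynomial equals $\calA Dg$ for some polynomial $g$.
\end{enumerate}
\end{assume}

Note that (O1) implies Assumption~\ref{assume:growth}. By (O2) we have the pointwise bound
\begin{equation}
\label{eq:OneSided}
  \sigma\cdot\zeta\le|\sigma|\dist(\zeta,\calK),\qquad\forall\zeta\in Z.
\end{equation}
Therefore, whenever $E(v)<\infty$, the integral
\[
  \Lambda(v)=\int_\Omega\sigma\cdot\calA Dv\diff x
\]
is well defined in $[-\infty,\infty)$, and $\Lambda(v)\lesssim(1+E(v))^{1/q}$. This is the meaning of the integral in (O3).

\begin{lemma}[semicontinuity]
\label{lem:Usc}
Let Assumption~\ref{assume:obstruction} hold. If $v_n\in g+W^{1,p}_0(\Omega)$ have bounded energy and $v_n\to v$ in $L^1$, then $\limsup_n\Lambda(v_n)\le\Lambda(v)$. In particular, the minimizer $u$ is inaccessible if $\Lambda(u)<\Lambda(g)$.
\end{lemma}
\begin{proof}
We have $Dv_n\rightharpoonup Dv$ in $L^p$ and $E(v)<\infty$. Let $\sigma_k=\sigma\mathbf 1_{\{|\sigma|\le k\}}$. By \eqref{eq:OneSided} and (O1),
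\[
  \Lambda(v_n)\le\int_\Omega\sigma_k\cdot\calA Dv_n\diff x+C\|\sigma-\sigma_k\|_{q'},
\]
with $C$ independent of $n$ and $k$. Let first $n\to\infty$. Then let $k\to\infty$, using monotone convergence for the positive and negative parts of $\sigma\cdot\calA Dv$. For the last claim, note that $\Lambda=\Lambda(g)$ on $g+W^{1,q}_0(\Omega)$, by (O2) and density.
\end{proof}

\begin{prop}[smooth data]
\label{prop:Data}
Let Assumption~\ref{assume:obstruction} hold. Then the minimizer is inaccessible for $f=0$ and some polynomial $g$, and also for $g=0$ and some $f\in C_c^\infty(\Omega)$.
\end{prop}
\begin{proof}
We begin with $f=0$. Split $\calA Du_*=\eta_0+\eta_1$, where $\eta_0$ is the pointwise projection of $\calA Du_*$ onto $\calK$. Then $\eta_1\in L^q$. The functions $\eta^k=\eta_1+\eta_0\mathbf 1_{\{|\eta_0|\le k\}}$ lie in $L^q$ and satisfy $\calA Du_*-\eta^k\in\calK$. By monotone convergence, $\int_\Omega\sigma\cdot\eta^k\diff x\to\Lambda(u_*)$. Fix $k$ such that this integral equals $-2c_0<0$.

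Given $\delta>0$, use (O4) to find a polynomial $g_0$ with $\|\calA Dg_0+\eta^k\|_q\le\delta$. For small $\delta$ we obtain
\[
  \Lambda(g_0)\ge c_0,\qquad\big\|\dist(\calA D(g_0+u_*),\calK)\big\|_q\le\delta.
\]
Let $g=tg_0$ with $t>0$. The minimizer satisfies $E(u)\le E(t(g_0+u_*))$, and so
\[
  \Lambda(u)\le C\Big(1+t^{p/q}\|D(g_0+u_*)\|_p^{p/q}+t\delta\Big),
\]
with $C$ independent of $t$ and $\delta$. Choose $\delta$ with $C\delta<c_0/2$, and then $t$ large. We get $\Lambda(u)<tc_0\le\Lambda(g)$, and Lemma~\ref{lem:Usc} applies.

Now let $g=0$. Let $w_n$ minimize $E(w)+\frac np\|w-u_*\|_p^p$ in $W^{1,p}_0(\Omega)$. Then $E(w_n)\le E(u_*)$ and $w_n\to u_*$ in $L^p$. By Lemma~\ref{lem:Usc} we can fix $n$ with $\Lambda(w_n)<0$. Since $E$ is convex and the penalty is differentiable, $w_n$ minimizes \eqref{eq:Problem} for the load
\[
  f_0=n|u_*-w_n|^{p-2}(u_*-w_n)\in L^{p'}(\Omega).
\]
Take $f_j\in C_c^\infty(\Omega)$ with $f_j\to f_0$ in $L^{p'}$. The corresponding minimizers $u_j$ have bounded energy and form a minimizing sequence for the load $f_0$. Thus $u_j\to w_n$ in $L^p$. By Lemma~\ref{lem:Usc}, for large $j$ we have $\Lambda(u_j)<0=\Lambda(0)$, so that $u_j$ is inaccessible.
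\end{proof}

\section{Construction of obstructions}
\label{sec:Construction}

From now on $d\ge3$, $l=d-2$, and $x=(x',y)\in\R^l\times\C$. We use two ranges $I$ for the polar angle of $y$, each with a compact core $I_0$:
\begin{itemize}
\item the \emph{sector}, where $I=(-\frac{3\pi}2,\frac{3\pi}2)$ and $I_0=[-\frac{11\pi}8,\frac{11\pi}8]$;
\item the \emph{cover} of order $N\in\mathbb N$, where $I=I_0=\R/2\pi N\Z$.
\end{itemize}
On the surface $M=(0,\infty)\times I$ we use $y=re^{i\theta}$ as a local Cartesian coordinate. Derivatives and integrals on $M$ refer to this coordinate. A \emph{cutoff} is a smooth function $\chi(r)$ with $0\le\chi\le1$, equal to one near $r=0$ and to zero for large $r$.

\subsection{Planar pairs}
\label{sub:Pairs}

Let $X,Z$ be Euclidean spaces, let $B_1,B_2:X\to Z$ be linear, and set $\calB=B_1\partial_{y_1}+B_2\partial_{y_2}$.

\begin{defn}[planar pair]
A \emph{planar pair} of degrees $(b,\beta)$ consists of maps
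\[
  V=r^ba(\theta):M\to X,\qquad\sigma=r^{-\beta-1}\varsigma(\theta):M\to Z,
\]
where $a,\varsigma\in C^1(\bar I)$ and $a$ is supported in $I_0$, together with a closed convex cone $\calK\subset Z$, such that:
\begin{enumerate}
\item[(P1)] $B_1^\top\partial_{y_1}\sigma+B_2^\top\partial_{y_2}\sigma=0$ on $M$.
\item[(P2)] $\calB V$ takes values in $\calK$, and $\sigma\cdot\zeta\le0$ on $M$ for all $\zeta\in\calK$.
\item[(P3)] $\int_M\sigma\cdot\calB(\chi V)\diff y\in[-\infty,0)$ for every cutoff $\chi$.
\end{enumerate}
\end{defn}

\subsubsection{The cover}

Here holomorphic functions suffice.

\begin{prop}[holomorphic pair]
\label{prop:Holo}
Let $X=Z=\C$, $\calB=\partial_{\bar y}$ and $\calK=\{0\}$. If $Nb\in\mathbb N$, there is a planar pair of degrees $(b,b)$ on the cover of order $N$.
\end{prop}
\begin{proof}
The power $y^b=r^be^{ib\theta}$ is well defined and holomorphic on $M$. Take $V=y^b$ and $\sigma=\overline{y^{-b-1}}$, so that $\sigma\cdot\zeta=\RE(y^{-b-1}\zeta)$. Then (P1) and (P2) hold. Since $\partial_{\bar y}\chi=\chi'(r)y/(2r)$, we have $\sigma\cdot\calB(\chi V)=\chi'(r)/(2r)$, and the integral in (P3) equals $-\pi N$.
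\end{proof}

\subsubsection{The sector}

On the sector $V$ has to vanish near the two edges, so it cannot be holomorphic. We replace the Cauchy--Riemann equation by a differential inequality.

\begin{prop}[pair on the sector]
\label{prop:Sector}
Let $b>0$. For every $\beta>b$ close enough to $b$ there is a planar pair of degrees $(b,\beta)$ on the sector, with $X=\R^n$, $Z=\R^{n\times2}$ and $\calB=\nabla$ for some $n$.
\end{prop}
\begin{proof}
We look for $V=r^ba(\theta)$ and $\sigma=(-\partial_{y_2}S,\partial_{y_1}S)$, where $S=r^{-\beta}s(\theta)$. Then (P1) holds. With $e_r=(\cos\theta,\sin\theta)$ and $e_\theta=(-\sin\theta,\cos\theta)$,
\[
  \nabla V=r^{b-1}(b\,a\otimes e_r+a'\otimes e_\theta),\qquad
  \sigma=-r^{-\beta-1}(\beta\,s\otimes e_\theta+s'\otimes e_r).
\]
Put $G(\theta,\vartheta)=a(\theta)\cdot s(\vartheta)$. For any two points of $M$ we find
\[
  \nabla V(r,\theta)\cdot\sigma(\rho,\vartheta)=r^{b-1}\rho^{-\beta-1}L[G](\theta,\vartheta),
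\]
where
\[
  L[G]=\sin(\theta-\vartheta)\,(G_{\theta\vartheta}-b\beta G)-\cos(\theta-\vartheta)\,(\beta G_\theta+bG_\vartheta).
\]
Call $G$ \emph{admissible} if it is a finite sum of products $a_i(\theta)s_i(\vartheta)$ of scalar functions in $C^2(\bar I)$, with every $a_i$ supported in $I_0$. Then $L[G]$ is continuous on $\bar I^2$. It suffices to find an admissible $G$ with
\begin{equation}
\label{eq:Goal}
  L[G]\le0\ \text{ on }\bar I^2,\qquad L[G](0,0)<0.
\end{equation}
Indeed, (P2) then holds with $\calK=\{\zeta:\sigma\cdot\zeta\le0\text{ on }M\}$. In (P3) the term with $\nabla\chi$ is integrable, and the other term is
\[
  \int_0^\infty\chi(r)r^{b-\beta-1}\diff r\int_IL[G](\theta,\theta)\diff\theta=-\infty.
\]

We use two observations.
\begin{itemize}
\item \emph{Reflection.} If $G$ is admissible, so is $G^\sharp(\theta,\vartheta)=-G(-\theta,-\vartheta)$, and $L[G^\sharp](\theta,\vartheta)=L[G](-\theta,-\vartheta)$.
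\item \emph{Absorption.} Suppose that $L[G_1]\le0$ everywhere, that $L[G_1]<0$ on a compact set, and that $L[G_2]\le0$ outside this set. Then, for large $\Gamma$, the function $L[G_2+\Gamma G_1]$ is nonpositive everywhere, and negative wherever $L[G_2]$ is.
\end{itemize}

\emph{Step 1: half-planes.} Let $[\alpha,\alpha+\pi]$ lie in the interior of $I_0$, and let $\sin(\alpha-\vartheta)\ne0$ for all $\vartheta\in[\vartheta_0,\vartheta_1]$. We claim that for every small $\eta>0$ there is an admissible $G$, vanishing for $\theta\notin[\alpha-\eta,\alpha+\pi+\eta]$, with
\[
  L[G]\le0\ \text{ for }\vartheta\ge\vartheta_0,\qquad
  L[G]<0\ \text{ on }[\alpha,\alpha+\pi]\times[\vartheta_0,\vartheta_1).
\]
Let $a_\alpha(\theta)=\sin^b(\theta-\alpha)$ on $(\alpha,\alpha+\pi)$, extended by zero. This function is absolutely continuous. For $\theta\in(\alpha,\alpha+\pi)$ the addition formulas give
\[
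  L[a_\alpha s]=b\sin^{b-1}(\theta-\alpha)\big(s'(\vartheta)\sin(\alpha-\vartheta)-\beta s(\vartheta)\cos(\alpha-\vartheta)\big).
\]
Take $s=\pm(\vartheta_1-\vartheta)_+^j$, with the sign of $\sin(\alpha-\vartheta)$ on $[\vartheta_0,\vartheta_1]$. For large $j$ the last factor is negative on $[\vartheta_0,\vartheta_1)$, and it vanishes for $\vartheta\ge\vartheta_1$. This remains true if $\alpha$ is replaced by any $\alpha'$ with $|\alpha'-\alpha|\le\eta$. Let $a$ be the average of $a_{\alpha'}$ against a smooth nonnegative weight that is supported in $|\alpha'-\alpha|<\eta$ and positive at $\alpha$. Then $a$ is smooth, and $G=as$ has the claimed properties.

\emph{Step 2: points off the diagonal.} Let $\eps=\pi/32$. We claim that for every $(\theta_*,\vartheta_*)\in[-\eps,\eps]^2$ with $\theta_*\ne\vartheta_*$ there is an admissible $G$ with $L[G]\le0$ everywhere and $L[G](\theta_*,\vartheta_*)<0$. By reflection we may assume $\vartheta_*<\theta_*$.

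Apply Step 1 with $[\vartheta_0,\vartheta_1]=[-\frac{3\pi}2,-\frac{13\pi}{16}]$, once with $\alpha=-\frac{3\pi}4$ and once with $\alpha=\frac\pi4$. Let $G_1$ be the sum of the two functions. Since $\vartheta_0$ is the left end of $I$, we have $L[G_1]\le0$ everywhere. Moreover, $L[G_1]<0$ on the compact set
\[
  R=\big[-\tfrac{3\pi}4,\tfrac{5\pi}4\big]\times\big[-\tfrac{3\pi}2,-\tfrac{7\pi}8\big].
\]
Apply Step 1 once more, with $\vartheta_0=-\frac{7\pi}8$ and $\vartheta_*<\vartheta_1<\alpha<\theta_*$. This is allowed because $0<\alpha-\vartheta<\pi$ on $[\vartheta_0,\vartheta_1]$. The resulting $G_2$ satisfies $L[G_2]\le0$ outside $R$ and $L[G_2](\theta_*,\vartheta_*)<0$. Absorption proves the claim.

\emph{Step 3: the diagonal.} Fix an integer $k>\max\{b,2\}$. With $\lambda=\eps-\theta$ and $\mu=\eps-\vartheta$, set
\[
  H=\lambda_+^{k+1}\mu_+^k-A\lambda_+^k\mu_+^{k+1},\qquad A=\frac{k+\beta}{k-b}.
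\]
For $\lambda,\mu>0$ we have
\[
  L[H]=\sin(\mu-\lambda)\,(H_{\lambda\mu}-b\beta H)+\cos(\mu-\lambda)\,(\beta H_\lambda+bH_\mu).
\]
Expanding the sine and the cosine gives $L[H]=(\lambda\mu)^{k-1}\big(Q+O((\lambda+\mu)^4)\big)$, where
\[
  Q=-k(k+1-b)\lambda^2+2(k+1)(k+\beta)\lambda\mu-Ak(k+1+\beta)\mu^2.
\]
The form $Q$ is negative definite if and only if
\[
  (k+1)^2(k+\beta)(k-b)<k^2(k+1-b)(k+1+\beta).
\]
For $\beta=b$ this reduces to $k^2b^2<(k+1)^2b^2$. It therefore holds for all $\beta$ close to $b$, and we fix such a $\beta>b$. Near $(\eps,\eps)$ we then have $L[H]\le0$, with strict inequality if $\lambda,\mu>0$.

Let $\psi$ be smooth, with $\psi=0$ on $(-\infty,0]$ and $\psi=1$ on $[\eps/2,\infty)$. Put $H_1=\psi(\theta)\psi(\vartheta)H$ and $H_2=H_1+H_1^\sharp$. Then $H_2$ is admissible and supported in $[-\eps,\eps]^2$, and $L[H_2]\le0$ near the two corners $\pm(\eps,\eps)$. In addition, there is $\eps'\in(0,\eps)$ with $L[H_2](\theta,\theta)<0$ for $\eps'\le|\theta|<\eps$.

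Take $\varphi\in C_c^\infty(-\eps,\eps)$ with $\varphi=1$ on $[-\eps',\eps']$, and set $H_3=\varphi(\theta)\varphi(\vartheta)(\theta-\vartheta)$. This function vanishes near both corners, and
\[
  L[H_3](\theta,\theta)=-(\beta-b)\varphi(\theta)^2.
\]
For large $\Gamma$, the function $G_0=H_2+\Gamma H_3$ thus satisfies $L[G_0](\theta,\theta)<0$ for all $|\theta|<\eps$, and $L[G_0]\le0$ near both corners.

\emph{Step 4: conclusion.} By Step 3, the closure of $\{L[G_0]>0\}$ is a compact subset of $[-\eps,\eps]^2$ that does not meet the diagonal. By compactness, a finite sum of functions from Step 2 has $L\le0$ everywhere and $L<0$ on this set. Absorption now gives \eqref{eq:Goal}.
\end{proof}

\subsection{Twisted domains}
\label{sub:Domains}

Let $\kappa\in[\frac12,1]$ and
\[
  \nu=2+\kappa(d-3).
\]

\begin{defn}[twisted domain]
A bounded Lipschitz domain $\Omega\subset\{y\ne0\}$ is \emph{twisted of type} $(I,\kappa)$ if:
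\begin{enumerate}
\item[(T1)] There is a continuous map $\Theta:\Omega\to I$ with $y=|y|e^{i\Theta(x)}$.
\item[(T2)] $|\{x\in\Omega:|y|<r\}|\lesssim r^\nu$ for $0<r\le1$.
\item[(T3)] There are $\delta\in(0,\pi/16)$ and a continuous curve $\gamma:I\to\R^l$, made of finitely many nonconstant affine pieces, with the following property. If
\[
  \theta\in I_0,\quad|\tau-\theta|\le\delta,\quad0<r\le\delta,\quad|x'-\gamma(\tau)|\le\delta r^\kappa,
\]
then $x=(x',re^{i\theta})$ belongs to $\Omega$ and $\Theta(x)=\theta$.
\end{enumerate}
\end{defn}

\begin{lemma}[polytopes]
\label{lem:Polytope}
There is a twisted polytope of type $(I,1)$ for the sector, and also for each cover if $d\ge4$.
\end{lemma}
\begin{proof}
Let $\omega=\pi/16$ and $I_j=[(j-\frac12)\omega,(j+\frac12)\omega]$. For the sector, let $|j|\le23$ and let $\gamma(\tau)$ be a multiple of $\tau e_1$. For the cover, let $j\in\Z/32N\Z$, and let $\gamma$ map the $I_j$ affinely onto the consecutive sides of a regular polygon in $\R^2\subset\R^l$. This is where $d\ge4$ is needed. In both cases, scale $\gamma$ so that nonconsecutive segments $\gamma(I_j)$ have $\ell^\infty$--distance larger than $2$. Define
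\[
  P_j=\Big\{(x',y):\ \dist_{\ell^\infty}(x',\gamma(I_j))<\RE(ye^{-ij\omega})<1,\ \ |\arg(ye^{-ij\omega})|<\omega\Big\},
\]
and $\Omega=\bigcup_jP_j$.

Each $P_j$ is an open convex polytope. Consecutive ones overlap, and the others have disjoint closures. Near any boundary point, $\Omega$ thus coincides with some $P_j\cup P_{j+1}$. This set is bounded and star-shaped with respect to a ball, hence Lipschitz. So $\Omega$ is a connected Lipschitz polytope.

On $P_j$ set $\Theta=j\omega+\arg(ye^{-ij\omega})$. These definitions agree on overlaps because $3\omega<2\pi$. For the sector, $|\Theta|<24\omega=\frac{3\pi}2$. This is (T1). In $\Omega$ the distance from $x'$ to the curve is $\lesssim|y|$, which gives (T2) with $\nu=l+1$.

For (T3) take $\delta=\omega/4$. The parameter $\tau$ lies in some $I_j$, and then $|\theta-j\omega|<\omega$ and $|x'-\gamma(\tau)|\le\delta r<r\cos\omega$. Hence $x\in P_j$ and $\Theta(x)=\theta$.
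\end{proof}

\begin{lemma}[regular domains]
\label{lem:Smooth}
Let $I$ be the sector and $\kappa\in[\frac12,1)$. There is a twisted domain of type $(I,\kappa)$ that is of class $C^1$ and diffeomorphic to a ball. For $\kappa=\frac12$ it is of class $C^\infty$.
\end{lemma}
\begin{proof}
Write $x'=(t,x'')\in\R\times\R^{l-1}$, where $x''$ is absent if $d=3$. Let $\psi$ be smooth, even and convex, with $\psi=0$ on $[-\frac{23\pi}{16},\frac{23\pi}{16}]$ and $\psi(\frac{3\pi}2)=1$. With $\hat y=ye^{-2it/3}$, define
\[
  \Omega=\big\{x:\ |x''|^{1/\kappa}+|\hat y|^2+\psi(t)<\RE\hat y\big\}.
\]
In the coordinates $(t,x'',\hat y)$ this is a nonempty bounded strict sublevel set of a convex function. That function is $C^1$, and it is $C^\infty$ if $\kappa=\frac12$. The claims on regularity and topology follow.

In $\Omega$ we have $\RE\hat y>0$ and $\psi(t)<\frac14$, so that $|t|<\frac{3\pi}2$. Hence $\Theta=\frac23t+\arg\hat y$ satisfies (T1). The bound $|x''|<|y|^\kappa$ gives (T2).

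For (T3) take $\gamma(\tau)=\tau e_1$ and $\delta$ small. Then $|t-\theta|\le2\delta$, so that $\psi(t)=0$ and
\[
  |\theta-\tfrac23t|\le\tfrac{11\pi}{24}+\tfrac43\delta\le\tfrac{23\pi}{48}.
\]
Consequently $|x''|^{1/\kappa}+|\hat y|^2\le2\delta r<r\cos\frac{23\pi}{48}\le\RE\hat y$, and $\arg\hat y=\theta-\frac23t$.
\end{proof}

\subsection{Lifting}
\label{sub:Lifting}

Given $\calB$ as in Section~\ref{sub:Pairs}, consider maps $v=(\Phi,W_1,\dots,W_l)$ with values in $X\times Z^l=\R^m$, and define $\calA$ by
\begin{equation}
\label{eq:A}
  \calA Dv=\calB\Phi+\sum_{j=1}^l\partial_{x_j}W_j.
\end{equation}
The formulas for $W$ in the next proof resemble Bogovski\u{\i}'s right inverse of the divergence.

\begin{prop}[lifting]
\label{prop:Lift}
Let $\Omega$ be twisted of type $(I,\kappa)$, and let $(V,\sigma,\calK)$ be a planar pair on $(0,\infty)\times I$ whose degrees satisfy
\begin{equation}
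\label{eq:Degrees}
  \frac\nu{p'}<b,\qquad\beta<\frac\nu{q'}-1.
\end{equation}
Then Assumption~\ref{assume:obstruction} holds, with $\calA$ given by \eqref{eq:A}, for every $F$ that satisfies (O1).
\end{prop}
\begin{proof}
By (T1), the map $x\mapsto(x',|y|,\Theta(x))$ identifies $\Omega$ with an open subset of $\R^l\times M$, and it is a local isometry. We regard $V$ and $\sigma$ as functions on $\Omega$ that are independent of $x'$. By (T2) and a dyadic decomposition,
\begin{equation}
\label{eq:Integrable}
  r^{-s}\in L^1(\Omega)\qquad\text{for all }s<\nu.
\end{equation}
Thus $\sigma\in L^{q'}(\Omega)$, by \eqref{eq:Degrees}. The rest of (O2) follows from (P2), (P1) and integration by parts. For (O4), let $W_1$ be an antiderivative in $x_1$ of the given polynomial and set the other components to zero. It remains to construct $u_*$.

\emph{Step 1: a density in the variable $x'$.} Take nonnegative functions $\varrho_0\in C_c^\infty(-\delta,\delta)$ and $\varrho\in C_c^\infty(B(0,\delta))$, on $\R$ and $\R^l$ respectively, with unit integrals. For $\theta$ in a neighborhood of $I_0$, set
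\[
  k(x',r,\theta,\tau)=\varrho_0(\tau-\theta)\,r^{-\kappa l}\varrho\Big(\frac{x'-\gamma(\tau)}{r^\kappa}\Big),
\]
and define the smooth functions
\[
  \phi=\int_Ik\diff\tau,\qquad
  Y^r=\kappa\int_Ik\,\frac{x'-\gamma(\tau)}r\diff\tau,\qquad
  Y^\theta=\int_Ik\,\frac{\gamma'(\tau)}r\diff\tau.
\]
Then $\phi\ge0$ and $\int_{\R^l}\phi\diff x'=1$. Let $\DIV'$ denote the divergence in $x'$. Differentiation in $r$, and integration by parts in $\tau$, give respectively
\[
  \partial_r\phi+\DIV'Y^r=0,\qquad r^{-1}\partial_\theta\phi+\DIV'Y^\theta=0.
\]
With $Y^1=\cos\theta\,Y^r-\sin\theta\,Y^\theta$ and $Y^2=\sin\theta\,Y^r+\cos\theta\,Y^\theta$, this reads
\begin{equation}
\label{eq:Continuity}
  \partial_{y_i}\phi+\DIV'Y^i=0,\qquad i=1,2.
\end{equation}

For fixed $(x',r,\theta)$, the set of $\tau$ with $|x'-\gamma(\tau)|\le\delta r^\kappa$ has measure $\lesssim r^\kappa$. Each derivative with respect to $x'$ or $y$ costs at most a factor $r^{-1}$. Since $\kappa(l-1)=\nu-2$, we obtain, for $r\le\delta$,
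\begin{equation}
\label{eq:Bounds}
  |\phi|+r|\nabla\phi|\lesssim r^{2-\nu},\qquad|Y^i|+r|DY^i|\lesssim r^{1-\nu}.
\end{equation}

\emph{Step 2: the singular map.} Fix a cutoff $\chi$ that vanishes for $r\ge\delta$. Define $u_*=(\Phi,W)\in C^1(\Omega)$ by
\[
  \Phi=\phi\,\chi V,\qquad W_j=\sum_{i=1}^2Y^i_j\,B_i(\chi V).
\]
By \eqref{eq:Bounds}, we have $r^{-1}|u_*|+|Du_*|\lesssim r^{b-\nu}$. This lies in $L^p(\Omega)$, by \eqref{eq:Degrees} and \eqref{eq:Integrable}. By (T3), the maps $(1-\chi(r/\epsilon))u_*$ have compact support in $\Omega$. They converge to $u_*$ in $W^{1,p}$ as $\epsilon\to0$. Hence $u_*\in W^{1,p}_0(\Omega)$.

From \eqref{eq:Continuity} we obtain
\[
  \calA Du_*=\phi\,\calB(\chi V)+\sum_{i=1}^2\big(\partial_{y_i}\phi+\DIV'Y^i\big)B_i(\chi V)=\phi\,\calB(\chi V).
\]
By (P2), the term $\phi\chi\calB V$ takes values in $\calK$. The remaining term contains $\nabla\chi$ and is therefore bounded. Thus $E(u_*)<\infty$. Finally, (T3) shows that $\Omega$ contains every point of $\R^l\times M$ at which $\phi\,\calB(\chi V)\ne0$. Integrating first in $x'$, and using (P3), we conclude that
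\[
  \int_\Omega\sigma\cdot\calA Du_*\diff x=\int_M\sigma\cdot\calB(\chi V)\diff y<0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}(b)--(d)]
If \eqref{eq:Threshold} fails, then $d\ge3$. The interval $(\nu/p',\nu/q'-1)$ is nonempty precisely when
\begin{equation}
\label{eq:Nu}
  \frac1p-\frac1q>\frac1\nu.
\end{equation}
In that case, pick $b$ in this interval. Proposition~\ref{prop:Sector} provides a pair on the sector whose degrees satisfy \eqref{eq:Degrees}. Let
\begin{equation}
\label{eq:F}
  F(\xi)=|\xi|^p+\dist(\calA\xi,\calK)^q.
\end{equation}
By Propositions~\ref{prop:Lift} and~\ref{prop:Data}, this integrand has inaccessible minimizers, for both kinds of data, on every twisted domain of type $(I,\kappa)$.

For (b), use Lemma~\ref{lem:Polytope}, where $\nu=d-1$. For (c), use Lemma~\ref{lem:Smooth}. Condition \eqref{eq:Nu} persists for $\kappa<1$ close to $1$, and $\kappa=\frac12$ gives $\nu=(d+1)/2$.

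For (d), take $\kappa=1$, choose $b$ rational, and choose $N$ with $Nb\in\mathbb N$. Use Proposition~\ref{prop:Holo} and Lemma~\ref{lem:Polytope} for the cover of order $N$. Then \eqref{eq:A} is \eqref{eq:Dbar}, and the integrand of Example~\ref{ex:Ortho} satisfies (O1) with $\calK=\{0\}$. We conclude as before.
\end{proof}

\section{Examples and limitations}
\label{sec:Examples}

The gap is not caused by a lack of smoothness or of convexity of the integrand.

\begin{example}[a polynomial integrand]
Let $d=4$, $p=2$ and $q=8$. Then \eqref{eq:Degrees} holds with $\nu=3$ and $b=\beta=\frac85$. On the polytope of Lemma~\ref{lem:Polytope} for the cover of order $5$, the uniformly convex energy
\[
  \int_\Omega\Big(|D\Phi|^2+|DW_1|^2+|DW_2|^2+\big|\partial_{\bar y}\Phi+\partial_{x_1}W_1+\partial_{x_2}W_2\big|^8\Big)\diff x
\]
of three complex valued functions has a Lavrentiev gap for suitable polynomial boundary values. If the exponent $8$ is replaced by $6$, then \eqref{eq:Threshold} holds and there is no gap on any Lipschitz domain.
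\end{example}

\begin{remark}[smooth integrands]
In \eqref{eq:F} we may replace the first term by $(1+|\xi|^2)^{p/2}$ and mollify the second, since this preserves (O1). Parts (b) and (c) of Theorem~\ref{thm:Main} thus hold with $F\in C^\infty$ and $D^2F$ positive definite everywhere.
\end{remark}

For the orthotropic system we can identify what the method computes.

\begin{cor}[spurious limit]
Let $F$, $\Omega$ and $f$ be as in Theorem~\ref{thm:Main}(d), with $g=0$. Besides the minimizer $u$, the system $-\DIV DF(Dv)=f$ has a distributional solution $\tilde u\ne u$ in $W^{1,p}_0(\Omega)$ with finite energy. For every consistent family, $u_h\to\tilde u$ in $L^p$.
\end{cor}
\begin{proof}
The space $\mathbb W=\{v\in W^{1,p}_0(\Omega):\calA Dv\in L^q\}$ is reflexive for the norm $\|Dv\|_p+\|\calA Dv\|_q$. On it, $J$ is continuous, coercive and G\^ateaux differentiable. Let $\mathbb H$ be the closure of $C_c^\infty(\Omega)$ in $\mathbb W$, and let $\tilde u$ be the minimizer of $J$ in $\mathbb H$. Both $u$ and $\tilde u$ solve the system in distributions. Since $u$ is inaccessible, $u\notin\mathbb H$. Finally, $u_h\in\mathbb H$, and consistency gives $J(u_h)\to J(\tilde u)$. Every weak limit point of $u_h$ therefore equals $\tilde u$.
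\end{proof}

In \cite{BDS} the energy space is defined as a closure of test functions and, for the orthotropic $\mathbf p$--Laplacian, identified with the space of all functions of finite energy and zero trace. These are the analogues of $\mathbb H$ and $\mathbb W$. For scalar problems the identification is correct, so the results of \cite{BDS} are not affected. The corollary shows that it can fail for systems. There one has to give up conformity: Crouzeix--Raviart elements converge for convex problems even in the presence of a gap \cite{Ortner}.

Two questions remain open. For $d\ge4$, we do not know whether a gap can occur on a $C^\infty$ domain when $1/(d-1)<1/p-1/q\le2/(d+1)$. For $d=3$, our integrand involves a cone and a number of components that we have not made explicit, and we do not know whether an integrand of the form \eqref{eq:Ortho} can have a gap.

\end{document}
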